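\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Rd}{{\mathbb{R}^d}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\overline{\a}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
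\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\uL}{\underline{L}}

\begin{document}

\title[Unique continuation for random equations]{Large-scale analyticity and almost optimal unique continuation for random elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large-scale analyticity, doubling and three-ellipsoid inequalities in stochastic homogenization. The coefficients are measurable, have arbitrary ellipticity ratio, and are a local function of an i.i.d.\ field. A solution with doubling ratio~$M$ on a large ellipsoid has doubling ratio at most~$M^{1+o(1)}$ on all smaller ones, down to the scale $\log M\,(\log\log M)^{C}$ or a random scale independent of~$M$. Up to the iterated logarithm, this is the scale which is optimal for periodic coefficients.
\end{abstract}

\maketitle

\section{Introduction}

A harmonic function in~$B_R$ is approximated in~$B_r$ by a harmonic polynomial of degree~$m$ with relative error~$(Cr/R)^{m+1}$, where~$C$ does not depend on~$m$. Its \emph{doubling ratio} is also monotone:
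\begin{equation}\label{e.harmonic}
\|u\|_{L^2(B_R)}\leq M\|u\|_{L^2(B_{R/2})}
\ \implies\
\|u\|_{L^2(B_r)}\leq M\|u\|_{L^2(B_{r/2})},\quad \forall r\leq R.
\end{equation}
These are the quantitative forms of analyticity and unique continuation. Both fail for general equations with measurable coefficients in dimension~$d\geq3$. If the equation homogenizes, one hopes to recover them above a minimal length scale, and the problem is to find how this scale depends on~$m$ and~$M$.

For periodic coefficients the problem was solved by Armstrong, Kuusi and Smart~\cite{AKS1,AKS2}: the minimal scales are~$Cm$ and~$C\log M$. Their proofs use correctors of every order, with exponential bounds. In a random medium, stationary correctors exist in general only for orders below~$d/2$ (see~\cite{Gu}), and the large-scale regularity theory does not track the dependence on~$m$. To our knowledge, the random case has remained open. We solve it here, up to a power of the logarithm of the minimal scale.

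\subsection*{Statement of the main results}
Let~$d\geq3$ and~$\Lambda\geq1$, and let~$(\omega_z)_{z\in\Zd}$ be i.i.d.\ random variables with values in a Polish space. We consider
\begin{equation}\label{e.pde}
-\nabla\cdot\a\nabla u=0,
\end{equation}
where
\begin{equation}\label{e.field}
\a(z+x)=\mathbf F\bigl(x,(\omega_{z+y})_{|y|_\infty\leq1}\bigr),\qquad z\in\Zd,\ x\in[0,1)^d,
\end{equation}
for a measurable map~$\mathbf F$ into the real symmetric matrices with $I_d\leq\mathbf F\leq\Lambda I_d$. This class contains random checkerboards, Poisson inclusions of radius at most one, and all periodic fields. With~$\ahom$ the homogenized matrix, set
\begin{equation*}
|x|_*:=(x\cdot\ahom^{-1}x)^{1/2},\qquad E_r:=\{|x|_*\leq r\},\qquad \|u\|_{\uL^2(U)}:=|U|^{-1/2}\|u\|_{L^2(U)}.
\end{equation*}

\begin{theorem}[Large-scale doubling and three-ellipsoid inequalities]\label{t.doubling}
There exist~$A,C<\infty$ and~$c>0$, depending only on~$(d,\Lambda)$, and a random variable~$\X$ with
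\begin{equation}\label{e.tail}
\P[\X>t]\leq C\exp\bigl(-c(\log t)^3\bigr),\qquad\forall t\geq1,
\end{equation}
such that the following holds. Let~$M\geq16$, and let~$u\in H^1(E_R)$ be a solution of~\eqref{e.pde} with $\|u\|_{\uL^2(E_R)}\leq M\|u\|_{\uL^2(E_{R/2})}$. Then, whenever
\begin{equation*}
\X\vee C\log M\,(\log\log M)^A\leq r\leq R,
\end{equation*}
we have
\begin{equation}\label{e.doubling}
\|u\|_{\uL^2(E_r)}\leq M^{1+C/\log\log M}\|u\|_{\uL^2(E_{r/2})}
\end{equation}
and
\begin{equation}\label{e.threeball}
\|u\|_{\uL^2(E_{r/2})}\leq M^{C/\log\log M}\|u\|_{\uL^2(E_{r/4})}^{1/2}\|u\|_{\uL^2(E_{r})}^{1/2}.
\end{equation}
\end{theorem}

Let~$\mathbb A_m$ be the space of solutions~$\psi$ of~\eqref{e.pde} in~$\Rd$ with $\|\psi\|_{\uL^2(E_r)}=o(r^{m+1})$ as~$r\to\infty$. Almost surely, it has the same dimension as the space of harmonic polynomials of degree at most~$m$~\cite[Chapter 3]{AKM}.

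\begin{theorem}[Large-scale analyticity]\label{t.analytic}
With~$A$, $C$ and~$\X$ as above, let~$m\geq2$ be an integer and let~$u\in H^1(E_R)$ solve~\eqref{e.pde}. There exists~$\psi\in\mathbb A_m$ such that, for every $r\in[\X\vee Cm(\log m)^A,R]$,
\begin{equation*}
\|u-\psi\|_{\uL^2(E_r)}\leq\Bigl(\frac{Cr}R\Bigr)^{m+\frac12}\|u\|_{\uL^2(E_R)}.
\end{equation*}
\end{theorem}

The same argument gives a unique continuation property at infinity.

\begin{corollary}\label{c.cone}
Almost surely, the following holds. If~$u$ solves~\eqref{e.pde} in~$\Rd$, satisfies $|u(x)|\leq\exp(|x|/(\log|x|)^{A+1})$ for large~$|x|$, and decays exponentially in some nonempty open cone, then~$u\equiv0$.
\end{corollary}

The minimal scale in Theorem~\ref{t.doubling} cannot be replaced by~$o(\log M)$, at least for~$d\geq4$. Indeed, Filonov~\cite{Fil} constructed a periodic operator in~$\mathbb R^{d-1}$ with a compactly supported eigenfunction. Adding a variable gives a solution of~\eqref{e.pde} which grows exponentially and is supported in a tube. For every large~$R$, a translate of it satisfies the hypothesis with~$M=e^{CR}$, vanishes in~$E_{cR}$, and does not vanish in~$E_{R/2}$. This example also shows that Corollary~\ref{c.cone} is false for solutions of exponential growth.

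The idea we take from~\cite{AKS2} is to approximate in two stages. The heterogeneous operator is first compared, very accurately, to the \emph{full} homogenized operator~$\sA$, which includes all higher-order terms. Since~$\sA$ has constant coefficients, a crude comparison with~$-\nabla\cdot\ahom\nabla$ then suffices to transfer a convexity inequality. To see why two stages are needed, put~$N=\log M$. Near~$|x|=r$ the solution has wavelength~$\ell\simeq r/N$, and a Carleman inequality tolerates arbitrary relative errors only up to size~$N^{-1/2}$. The usual homogenization error is a negative power of~$\ell$, which is much larger when~$\ell$ is a power of~$\log N$.

In the random case~$\sA$ cannot be defined by a power series. Instead we conjugate the equation by a linear exponential and define the correctors and~$\sA$, one frequency at a time, from an averaged resolvent. The conjugated symbol vanishes in codimension two, so the squared~$\ell^2$ norm of the Green function diverges only logarithmically. This lets us close a loop of three estimates. A bound on the Green function makes the correctors small. Small correctors make the symbol of~$\sA$ a small \emph{Lipschitz} perturbation of the usual one. Such a perturbation still vanishes in codimension two, which improves the bound on the Green function.

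\subsection*{Comparison to previous works}
For periodic coefficients, Lin and Shen~\cite{LS} proved a doubling inequality with implicit dependence on~$M$. Quantitative estimates followed in~\cite{KZ,AKS1,KZZ}, and~\cite{AKS2} reached the scale~$C\log M$ with doubling ratio~$M^{C\log\log M}$. See~\cite{Ch} for recent work on parabolic equations. Theorem~\ref{t.analytic} is the random counterpart of~\cite[Theorem 1.1]{AKS1}, which has minimal scale~$Cm$ and exponent~$m+1$.

For random coefficients, large-scale regularity was developed in~\cite{AS,GNO,FO,AKM}. It gives the estimate of Theorem~\ref{t.analytic}, with exponent~$m+1$, but with an unspecified constant~$C(m)$. Combining the error estimates of~\cite{AS,AKM} directly with~\eqref{e.harmonic} gives a doubling inequality on scales~$r\geq M^C$. We know of no earlier result for random coefficients on scales which are a power of~$\log M$.

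Several of our tools come from elsewhere. The symbol of the averaged Green function, without exponential weights, was studied by Conlon and Naddaf~\cite{CN} and Bourgain~\cite{Bo}. The coarse-graining in Section~\ref{ss.coarse} is the block averaging of Ba{\l}aban~\cite{Ba}. Hermitization~\cite{Gi} and induction on the spectral parameter~\cite{ESY} are standard in random matrix theory. Black, Drogin and Hern\'andez~\cite{BDH} used concentration inequalities and $\ell^p\to\ell^q$ resolvent bounds in place of diagrammatic expansions for the Anderson model, and Section~\ref{ss.symbol} is in that spirit. The commutator and duality arguments for Carleman inequalities are H\"ormander's~\cite{H}; for convexified logarithmic weights see~\cite{KT}.

\subsection*{Outline of the paper}
Section~\ref{s.prelims} states the results we quote and reduces the equation to a weakly disordered one on a lattice. In Section~\ref{s.A} we construct~$\sA$ and deduce a local Carleman inequality. In Section~\ref{s.proofs} we obtain a Carleman inequality with power weights and derive the results above from it.

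\section{Preliminaries}\label{s.prelims}

\subsection{Notation}
Unless stated otherwise, the constants~$C$ and~$c$, and the meaning of ``large'', depend only on~$(d,\Lambda)$. A norm without subscript is an~$L^2$ or~$\ell^2$ norm, or the associated operator norm, and~$O(t)$ is a quantity of norm at most~$Ct$. We put $\square_z:=z+[0,1)^d$ and $\cQ:=(-2,2)^d$. On~$\Zd$ or on a discrete torus, $p(D)$ is the operator which multiplies~$e^{i\xi\cdot x}$ by~$p(\xi)$. We write~$\cL=-\nabla\cdot\a\nabla$ for the coefficient field under discussion. If~$\cL v=f+\nabla\cdot F$ and~$\chi$ is Lipschitz, then
\begin{equation}\label{e.product}
\cL(\chi v)=\bigl(\chi f-\nabla\chi\cdot(F+\a\nabla v)\bigr)+\nabla\cdot\bigl(\chi F-v\a\nabla\chi\bigr).
\end{equation}

\subsection{Concentration inequalities}
Let~$X$ be a bounded function of finitely many independent variables. Denote by~$X^j$ its value after the~$j$th variable is replaced by an independent copy. If~$X$ takes values in a Hilbert space, the Efron--Stein inequality gives
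\begin{equation}\label{e.ES}
\E\|X-\E X\|^2\leq\sum_j\E\|X^j-X\|^2.
\end{equation}
If~$X$ is real and $\sum_j(X-X^j)_+^2\leq v$ for a constant~$v$, then by~\cite[Corollary 3]{BLM},
\begin{equation}\label{e.BLM}
\P[X>\E X+t]\leq\exp(-t^2/4v),\qquad\forall t>0.
\end{equation}
For a Hermitian matrix~$X$ and~$q\in\N$, \cite[Theorem 4.2]{PMT} and Jensen's inequality give $\E\operatorname{tr}(X-\E X)^{2q}\leq(Cq)^q\,\E\operatorname{tr}(\sum_j(X^j-X)^2)^q$. Applying this to $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$ yields the following. Let~$X$ be a matrix with at most~$k$ rows and~$k$ columns. Suppose that~$Y$ is a random variable such that $\sum_j\|(X^j-X)v\|^2\leq Y^2\|v\|^2$ for all vectors~$v$, and likewise for~$X^*$. Then
\begin{equation}\label{e.PMT}
\E\|X-\E X\|^{2q}\leq 2k\,(Cq)^q\,\E Y^{2q}.
\end{equation}

\subsection{Homogenization of the flux}
For~$z\in\Zd$ and~$\ell\in\N$, put $\a_{z,\ell}:=\a(z+\ell\,\cdot)$, and let~$\phi_k\in H^1_0(\cQ)$ solve $\nabla\cdot\a_{z,\ell}(e_k+\nabla\phi_k)=0$. We call~$(z,\ell)$ \emph{good} if
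\begin{equation*}
\|\phi_k\|_{L^2(\cQ)}+\|\a_{z,\ell}(e_k+\nabla\phi_k)-\ahom e_k\|_{H^{-1}(\cQ)}\leq\ell^{-\beta},\qquad k=1,\dots,d.
\end{equation*}
The field~\eqref{e.field} is~$\Zd$-stationary with finite range of dependence. Hence the error estimate for the Dirichlet problem in~\cite[Chapter 2]{AKM}, applied to affine boundary data, provides~$\beta(d,\Lambda)\in(0,1)$ such that
\begin{equation}\label{e.good}
\P[(z,\ell)\text{ is not good}]\leq C\exp(-\ell^\beta).
\end{equation}
This is the only result from stochastic homogenization that we use. We set $\alpha:=\beta/(2+d/2)$.

\begin{lemma}\label{l.flux}
Suppose that~$(z,\ell)$ is good and $-\nabla\cdot\a_{z,\ell}\nabla u=f+\nabla\cdot F$ in~$\cQ$. For every~$H^1$ vector field~$\mathbf g$ supported in~$[-1,1]^d$, with norms taken over~$\cQ$,
\begin{equation*}
\Bigl|\int\mathbf g\cdot(\a_{z,\ell}-\ahom)\nabla u\Bigr|\leq C\bigl(\ell^{-\alpha}\|\nabla u\|+\ell^{-\alpha}\|f\|+\|F\|\bigr)\|\mathbf g\|_{H^1}.
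\end{equation*}
\end{lemma}

\begin{proof}
Write~$\a$ for~$\a_{z,\ell}$. By subtracting the solution in~$H^1_0(\cQ)$ with right side~$\nabla\cdot F$, and then a constant, we may assume that~$F=0$ and that~$u$ has mean zero. The field $\mathbf q_k:=\a(e_k+\nabla\phi_k)-\ahom e_k$ is divergence free. Thus, for~$g\in C^2_c(\cQ)$,
\begin{equation*}
\int g\,e_k\cdot(\a-\ahom)\nabla u=-\int u\,\mathbf q_k\cdot\nabla g-\int fg\phi_k+\int\phi_k\nabla g\cdot\a\nabla u,
\end{equation*}
which is bounded by $C\ell^{-\beta}(\|\nabla u\|+\|f\|)\|g\|_{C^2}$. The mollification~$\mathbf g_t$ of~$\mathbf g$ at scale~$t$ satisfies $\|\mathbf g-\mathbf g_t\|\leq Ct\|\mathbf g\|_{H^1}$ and $\|\mathbf g_t\|_{C^2}\leq Ct^{-1-d/2}\|\mathbf g\|_{H^1}$. Take~$t=\frac12\ell^{-\alpha}$.
\end{proof}

\subsection{The coarse-grained operator}\label{ss.coarse}
In this subsection~$\a$ is any symmetric field with~$I_d\leq\a\leq\Lambda I_d$. Let $J:\ell^2(\Zd)\to L^2(\Rd)$ be the piecewise constant extension, so that $J^*u(z)=\int_{\square_z}u$. By the Poincar\'e inequality, $\cL+JJ^*$ is coercive on~$H^1(\Rd)$. Define
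\begin{equation*}
T:=(\cL+JJ^*)^{-1}\qquad\text{and}\qquad H:=I-J^*TJ.
\end{equation*}
For every~$u\in H^1(\Rd)$ we have the exact identities
\begin{equation}\label{e.exact}
u=T(\cL u+JJ^*u)\qquad\text{and}\qquad HJ^*u=J^*T\cL u.
\end{equation}
There is~$c_0(d,\Lambda)>0$ such that, if~$|\nabla\varphi|\leq c_0$ and $u=T(f+\nabla\cdot F)$, then
\begin{equation}\label{e.CT}
\|e^\varphi u\|+\|e^\varphi\nabla u\|\leq C\bigl(\|e^\varphi f\|+\|e^\varphi F\|\bigr).
\end{equation}
For bounded~$\varphi$ this follows by testing with~$e^{2\varphi}u$, since conjugation by~$e^\varphi$ changes the coercive form by~$O(c_0)$. The general case follows by truncating~$\varphi$.

In particular, $u_y:=T1_{\square_y}$ satisfies $\|u_y\|_{H^1(\square_x)}\leq Ce^{-c_0|x-y|}$, and so
\begin{equation}\label{e.decay}
|H(x,y)|\leq Ce^{-c_0|x-y|}.
\end{equation}
If primes refer to a second coefficient field~$\a'$, then testing the equation for~$u_y$ with~$u_x'$, and conversely, gives
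\begin{equation}\label{e.difference}
H(x,y)-H'(x,y)=\int\nabla u_x'\cdot(\a-\a')\nabla u_y.
\end{equation}
Therefore
\begin{equation}\label{e.sensitivity}
|H(x,y)-H'(x,y)|\leq C\sum_{j\,:\,\a\not\equiv\a'\text{ in }\square_j}e^{-c_0|x-j|-c_0|y-j|}.
\end{equation}

Let~$H_0=h(D)$ be the operator obtained from the constant field~$\ahom$. For $\xi\notin2\pi\Zd$, the symbol of $J^*(-\nabla\cdot\ahom\nabla)^{-1}J$ is
\begin{equation*}
g(\xi)=\sum_{k\in2\pi\Zd}\frac{s(\xi+k)}{(\xi+k)\cdot\ahom(\xi+k)},\qquad s(\xi):=\prod_{i=1}^d\frac{\sin^2(\xi_i/2)}{(\xi_i/2)^2},
\end{equation*}
and $h=1-g/(1+g)=1/(1+g)$. The function $(1+g(\xi))\,\xi\cdot\ahom\xi$ is holomorphic and bounded in a fixed complex neighborhood of~$[-\pi,\pi]^d$. On this cube it is at least~$s(\xi)\geq c$. We can thus fix~$\kappa(d,\Lambda)\in(0,c_0/10]$ with the following property. If~$\zeta\in\Rd$ and~$\kappa\leq|\zeta|\leq2\kappa$, then the symbol of $e^{\zeta\cdot x}H_0e^{-\zeta\cdot x}$ factors as
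\begin{equation}\label{e.p}
p(\xi):=h(\xi+i\zeta)=b(\xi)\,(\xi+i\zeta)\cdot\ahom(\xi+i\zeta),\qquad\xi\in[-\pi,\pi]^d,
\end{equation}
with~$|b|\geq c$ and~$\|b\|_{C^2}\leq C$, and its zero set
\begin{equation*}
\Gamma_\zeta:=\{\xi\in\Rd:\ \xi\cdot\ahom\zeta=0,\ \ \xi\cdot\ahom\xi=\zeta\cdot\ahom\zeta\}
\end{equation*}
lies in~$(-1,1)^d$. On~$[-\pi,\pi]^d$ we have $\operatorname{dist}(\xi,\Gamma_\zeta)\leq C|p(\xi)|$. On~$\Gamma_\zeta$ we have $\nabla p=2b\,\ahom(\xi+i\zeta)$, so the differential of $p:\Rd\to\C$ is uniformly surjective there.

\section{The homogenized operator \texorpdfstring{$\sA$}{A} for growing solutions}\label{s.A}

\subsection{Correctors and the homogenized symbol}\label{ss.symbol}
Let $\T:=(\Z/n\Z)^d$ and $\T^*:=\frac{2\pi}n\Zd/2\pi\Zd$, both with the quotient distance. Put
\begin{equation*}
K:=\log n\qquad\text{and}\qquad\lambda:=K^{-9}.
\end{equation*}
Let~$W=(W(x,y))_{x,y\in\T}$ be a random matrix which is a function of independent variables indexed by~$j\in\T$. We assume that its law is invariant under translations of~$\T$ and that, surely,
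\begin{equation}\label{e.W}
|W(x,y)|\leq\lambda e^{-\kappa|x-y|},\qquad |W^j(x,y)-W(x,y)|\leq\lambda e^{-\kappa|x-j|-\kappa|y-j|}.
\end{equation}
With~$p$ as in~\eqref{e.p}, set~$P:=p(D)+W$. The next proposition replaces~$P$ by a constant-coefficient operator with an error much smaller than~$\eta$, although~$\eta$ may be far smaller than~$\|W\|$.

\begin{proposition}\label{p.A}
Let~$n$ be large and~$\eta\in[1/n,1]$. There is a deterministic function~$\sA:\T^*\to\C$ with
\begin{equation}\label{e.Lip}
\sup|\sA-p|+\operatorname{Lip}(\sA-p)\leq K^{-6}
\end{equation}
such that the following holds with probability at least~$1-\exp(-K^3)$. For every~$U\in\ell^2(\T)$ there exists~$V\in\ell^2(\T)$ with
\begin{equation}\label{e.approx}
\eta\|U-V\|+\|PU-\sA(D)V\|\leq K^{-6}\bigl(\eta\|U\|+\|PU\|\bigr).
\end{equation}
\end{proposition}

\begin{proof}
On~$\ell^2(\T;\C^2)$ define
\begin{equation*}
\cD:=\begin{pmatrix}0&P\\P^*&0\end{pmatrix},\qquad\cR:=(\cD-i\eta)^{-1},\qquad Z=Z_\eta:=\max_e\|\cR e\|,
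\end{equation*}
where~$e$ runs over the~$2n^d$ standard basis vectors. Let~$\cD_0$ be the operator~$\cD$ with~$W=0$, and let~$\cD_0(\xi)$ be its symbol. Since~$\cD$ is self-adjoint, we have $c\leq Z\leq\eta^{-1}\leq n$ and~$Z_\eta\leq2Z_{2\eta}$, and~$Z$ is the~$\ell^1\to\ell^2$ norm of both~$\cR$ and~$\cR^*$.

We will show that the hypothesis
\begin{equation}\label{e.hyp}
\E Z_\eta\leq2K
\end{equation}
implies both the proposition and the better bound~$\E Z_\eta\leq K$. The latter gives~\eqref{e.hyp} for~$\eta/2$. As~\eqref{e.hyp} is trivial for~$\eta\geq\frac12$, the proposition then follows by induction.

\smallskip
\emph{Step 1. Concentration of~$Z$.} By~\eqref{e.W} and Young's inequality, every vector~$v$ satisfies $\sum_j\|(\cD^j-\cD)v\|_{\ell^1}^2\leq C\lambda^2\|v\|^2$. Since $\cR^j-\cR=-\cR^j(\cD^j-\cD)\cR$, we obtain
\begin{equation}\label{e.key}
\sum_j(Z^j)^{-2}\|(\cR^j-\cR)v\|^2\leq C\lambda^2\|\cR v\|^2.
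\end{equation}
The same holds for~$\cR^*$. If~$e$ attains the maximum defining~$Z$, then $Z-Z^j\leq\|(\cR^j-\cR)e\|$, and so~\eqref{e.key} gives
\begin{equation*}
\sum_j\Bigl(\frac1{Z^j}-\frac1Z\Bigr)_+^2=\sum_j\frac{(Z-Z^j)_+^2}{(ZZ^j)^2}\leq C\lambda^2.
\end{equation*}
By~\eqref{e.hyp} and Jensen's inequality, $\E[1/Z]\geq1/(2K)$. Applying~\eqref{e.BLM} to~$-1/Z$, we get $\P[Z>4K]\leq\exp(-cK^{16})$. Each~$Z^j$ has the law of~$Z$. Hence $\widehat Z:=Z\vee\max_jZ^j$ satisfies
\begin{equation}\label{e.Z}
\P[\widehat Z>4K]\leq\exp(-K^{15})\qquad\text{and}\qquad\widehat Z\leq e^K.
\end{equation}

\smallskip
\emph{Step 2. The correctors.} For~$\xi\in\T^*$, let $\iota_\xi:\C^2\to\ell^2(\T;\C^2)$ be the isometry $w\mapsto n^{-d/2}e^{i\xi\cdot x}w$. By translation invariance, $(\E\cR)\iota_\xi=\iota_\xi G(\xi)$ for a~$2\times2$ matrix~$G(\xi)$. We have
\begin{equation*}
\tfrac1{2i}\bigl(G(\xi)-G(\xi)^*\bigr)=\eta\,\E\bigl[(\cR\iota_\xi)^*\cR\iota_\xi\bigr]\geq c\eta,
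\end{equation*}
so~$G(\xi)$ is invertible and~$\|G(\xi)^{-1}\|\leq Cn$. The corrected plane wave $\psi_\xi:=\cR\iota_\xi G(\xi)^{-1}$ satisfies $\|\psi_\xi\|\leq Cn^2$ and
\begin{equation}\label{e.corrector}
(\cD-i\eta)\psi_\xi=\iota_\xi G(\xi)^{-1},\qquad\E\psi_\xi=\iota_\xi.
\end{equation}
It plays the role of the series of correctors in~\cite{AKS2}. We apply~\eqref{e.ES} and~\eqref{e.key} to its two columns, and then use~\eqref{e.Z}:
\begin{equation*}
\E\|\psi_\xi-\iota_\xi\|^2\leq C\lambda^2\,\E\bigl[\widehat Z^2\|\psi_\xi\|^2\bigr]\leq C\lambda^2K^2\bigl(1+\E\|\psi_\xi-\iota_\xi\|^2\bigr)+Cn^6e^{-K^{15}}.
\end{equation*}
It follows that
\begin{equation}\label{e.small}
\E\|\psi_\xi-\iota_\xi\|^2\leq CK^{-16}.
\end{equation}
In the same way, $\widetilde\psi_\xi:=\cR^*\iota_\xi(G(\xi)^*)^{-1}$ has mean~$\iota_\xi$ and satisfies~\eqref{e.small}.

\smallskip
\emph{Step 3. The symbol.} Conjugation by~$\operatorname{diag}(1,-1)$ maps~$\cR$ to~$-\cR^*$, and hence~$G^{-1}$ to~$-(G^{-1})^*$. The Hermitian part of~$G(\xi)^{-1}$ therefore has the form
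\begin{equation*}
\cD_1(\xi)=\begin{pmatrix}0&\sA(\xi)\\ \overline{\sA(\xi)}&0\end{pmatrix},
\end{equation*}
and this defines~$\sA$. By~\eqref{e.corrector}, $G(\xi)^{-1}=\E[\psi_\xi^*(\cD-i\eta)\psi_\xi]$, so its anti-Hermitian part is~$-i\eta\,\E[\psi_\xi^*\psi_\xi]$. Thus~\eqref{e.small} gives $G^{-1}=\cD_1-i\eta+O(K^{-16}\eta)$. By a Neumann series,
\begin{equation}\label{e.G}
\|G-(\cD_1-i\eta)^{-1}\|\leq CK^{-16}\eta^{-1}\qquad\text{and}\qquad\|G\|^2\leq\frac4{|\sA|^2+\eta^2}
\end{equation}
at each~$\xi$. Again by~\eqref{e.corrector},
\begin{equation*}
G(\xi)^{-1}=\cD_0(\xi)-i\eta+\E[\iota_\xi^*(\cD-\cD_0)\psi_\xi],
\end{equation*}
which shows that~$|\sA-p|\leq C\lambda$. For the Lipschitz bound, let~$\Theta$ be multiplication by~$e^{i(\xi'-\xi)\cdot x}$, so that~$\Theta\iota_\xi=\iota_{\xi'}$. From~\eqref{e.corrector} and $\widetilde\psi_{\xi'}^*(\cD-i\eta)=G(\xi')^{-1}\iota_{\xi'}^*$ we get the identity
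\begin{equation}\label{e.Ward}
G(\xi')^{-1}-G(\xi)^{-1}=\E\bigl[\widetilde\psi_{\xi'}^*\,[\cD,\Theta]\,\psi_\xi\bigr].
\end{equation}
Schur's test gives $\|[\cD_0,\Theta]\|\leq C|\xi-\xi'|$ and $\|[\cD-\cD_0,\Theta]\|\leq C\lambda|\xi-\xi'|$. By~\eqref{e.small}, the right side of~\eqref{e.Ward} therefore differs from $\iota_{\xi'}^*[\cD_0,\Theta]\iota_\xi=\cD_0(\xi')-\cD_0(\xi)$ by at most~$CK^{-8}|\xi-\xi'|$. This proves~\eqref{e.Lip}.

\smallskip
\emph{Step 4. The improved bound on~$Z$.} We claim that
\begin{equation}\label{e.sublevel}
\#\{\xi\in\T^*:|\sA(\xi)|\leq t\}\leq Ct^2n^d,\qquad\forall t\geq1/n.
\end{equation}
We may assume that~$t$ is small, so that the set lies in a small neighborhood of~$\Gamma_\zeta$. Since~$dp$ is surjective on~$\Gamma_\zeta$, this neighborhood is covered by~$C$ cubes, each with a pair of indices~$k,l$ such that $|p(\xi)-p(\xi')|\geq c|\xi-\xi'|$ for~$\xi,\xi'$ in the cube with $\xi-\xi'\in\operatorname{span}(e_k,e_l)$. By~\eqref{e.Lip}, the same is true of~$\sA$. Each such planar slice of a cube thus contains at most~$C(tn)^2$ points of the set, and~\eqref{e.sublevel} follows.

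By Plancherel's identity, \eqref{e.G}, and~\eqref{e.sublevel} summed over dyadic~$t$, every basis vector~$e$ satisfies
\begin{equation*}
\|(\E\cR)e\|^2\leq n^{-d}\sum_\xi\|G(\xi)\|^2\leq CK.
\end{equation*}
Let~$q:=\lceil K^3\rceil$. Then $\E\widehat Z^{4q}\leq(5K)^{4q}$ by~\eqref{e.Z}, and~$n^{d/q}\leq2$. By~\eqref{e.key}, we may apply~\eqref{e.PMT} to the column~$X=\cR e$ with~$Y=C\lambda\widehat Z^2$. Summing the result over~$e$ and taking the~$2q$th root gives
\begin{equation*}
\E\max_e\|(\cR-\E\cR)e\|\leq Cq^{1/2}\lambda K^2\leq1.
\end{equation*}
Hence $\E Z\leq CK^{1/2}+1\leq K$, as required for the induction.

\smallskip
\emph{Step 5. Proof of~\eqref{e.approx}.} We apply~\eqref{e.PMT} to~$X=\cR$ with $Y=C\lambda\widehat Z\eta^{-1}$. By Markov's inequality and~\eqref{e.G}, with probability at least~$1-e^{-q}$,
\begin{equation*}
\|\cR-(\cD_1(D)-i\eta)^{-1}\|\leq CK^{-13/2}\eta^{-1}.
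\end{equation*}
Given~$U$, put $w:=(\cD-i\eta)(0,U)=(PU,-i\eta U)$ and $(V_1,V):=(\cD_1(D)-i\eta)^{-1}w$. Then $\eta\|V_1\|+\eta\|U-V\|\leq CK^{-13/2}\|w\|$, while $\sA(D)V-PU=i\eta V_1$. This yields~\eqref{e.approx}.
\end{proof}

\subsection{A local Carleman inequality}
From now on, given a large number~$N$, we write
\begin{equation*}
L:=\log N\qquad\text{and}\qquad\rho:=N^{1/2}L^2.
\end{equation*}

\begin{proposition}\label{p.local}
Fix~$C_1\geq1$ and allow constants to depend on it. Let~$N$ be large, $z\in\Zd$, and~$\ell\geq L^{21/\alpha}$ an integer. Let~$\kappa\leq|\zeta|\leq2\kappa$, and let~$Q$ be a real symmetric matrix with~$|Q|\leq C_1$ and
\begin{equation}\label{e.pseudoconvex}
\ahom\xi\cdot Q\ahom\xi+\ahom\zeta\cdot Q\ahom\zeta\geq C_1^{-1}L^{-3},\qquad\forall\xi\in\Gamma_\zeta.
\end{equation}
Put $\varphi(x):=\zeta\cdot x+\frac1{2N}x\cdot Qx$. With probability at least~$1-\exp(-cL^3)$, all~$u\in H^1$ and~$f,F\in L^2$ supported in~$B_\rho$ with $-\nabla\cdot\a_{z,\ell}\nabla u=f+\nabla\cdot F$ satisfy
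\begin{equation*}
\|e^\varphi u\|+\|e^\varphi\nabla u\|\leq CN^{1/2}L^{3/2}\bigl(\|e^\varphi f\|+\|e^\varphi F\|\bigr).
\end{equation*}
\end{proposition}

\begin{proof}
By stationarity we may take~$z=0$. Set $n:=\lceil N^{1/2}L^4\rceil$ and~$\eta:=n/N$. Then~$\eta\in[1/n,1]$ and $K=\log n\in[L/2,L]$. Define the~$n$-periodic function
\begin{equation*}
\vartheta(x):=\frac1{2N}\,y(x)\cdot Qy(x),\qquad y_k(x):=\frac n{2\pi}\sin\frac{2\pi x_k}n.
\end{equation*}
It satisfies $|\nabla^k\vartheta|\leq Cn^{2-k}/N$ for~$k\leq3$. On~$B_{2\rho}$,
\begin{equation}\label{e.theta}
\Bigl|\vartheta-\frac{x\cdot Qx}{2N}\Bigr|\leq\frac{C\rho^4}{Nn^2}\leq C\qquad\text{and}\qquad|N\nabla^2\vartheta-Q|\leq\frac{C\rho^2}{n^2}\leq CL^{-4}.
\end{equation}
We may therefore redefine $\varphi:=\zeta\cdot x+\vartheta$, and then~$|\nabla\varphi|\leq3\kappa$ everywhere. Let~$H$ be the coarse-grained operator of~$\a_{0,\ell}$. It suffices to prove that
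\begin{equation}\label{e.lattice}
\|e^\varphi He^{-\varphi}U\|\geq cN^{-1/2}L^{-3/2}\quad\text{whenever }\|U\|=1\text{ and }\operatorname{supp}U\subseteq B_{2\rho}.
\end{equation}
Indeed, \eqref{e.lattice}, \eqref{e.CT} and the second identity in~\eqref{e.exact} bound~$\|e^\varphi J^*u\|$. The first identity and~\eqref{e.CT} then bound~$u$ and~$\nabla u$.

\smallskip
\emph{Step 1. Reduction to the torus.} Group the variables into i.i.d.\ blocks $(\omega_x)_{x\in\ell\square_j}$, $j\in\Zd$. Keep the blocks with~$j\in[-n/2,n/2)^d$ and repeat them periodically. Let~$H^\sharp$ be the coarse-grained operator of the resulting field. Let~$\widetilde W(x,y)$ be the point of $[-L^{-20},L^{-20}]$ nearest to $H^\sharp(x,y)-H_0(x,y)$, and define a matrix on~$\T$ by
\begin{equation*}
W(x,y):=\sum_{k\in n\Zd}e^{\zeta\cdot(x+k-y)}\,\widetilde W(x+k,y).
\end{equation*}
Its law is translation invariant. Resampling block~$j$ changes the periodic field only within distance~$C$ of~$j+n\Zd$. The truncation preserves the bounds~\eqref{e.decay} and~\eqref{e.sensitivity}. Taking their geometric means with the bound~$2L^{-20}$, and using~$\kappa\leq c_0/10$, we obtain~\eqref{e.W}, because~$CL^{-10}\leq\lambda$. Thus Proposition~\ref{p.A} applies to~$P=p(D)+W$.

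We work on the event that its conclusion holds and that~$(\ell j,\ell)$ is good for all~$|j|\leq n$. By~\eqref{e.good}, this event has the required probability.

Let~$|y|\leq2\rho$ and~$x\in\Zd$. We use~\eqref{e.difference} with~$\a'=\ahom$, in which case $\|u_x'\|_{H^2}\leq C$. Split~$\nabla u_x'$ by a partition of unity subordinate to the cubes~$j+[-1,1]^d$. For~$|j|\leq n$, apply Lemma~\ref{l.flux} to~$u_y$, with $f=1_{\square_y}-JJ^*u_y$. In view of the exponential decay of~$u_y$, we get
\begin{equation*}
|H(x,y)-H_0(x,y)|\leq C\ell^{-\alpha}+Ce^{-cn}\leq CL^{-21}.
\end{equation*}
Moreover, $|H(x,y)-H^\sharp(x,y)|\leq Ce^{-cn}e^{-c_0|x-y|/2}$ by~\eqref{e.sensitivity}. So the truncation has no effect on the columns with~$|y|\leq2\rho$. Regard~$U$ from~\eqref{e.lattice} as a function on~$\T$. Then $e^\vartheta Pe^{-\vartheta}U$ is the periodization of $e^\varphi H^\sharp e^{-\varphi}U$, which decays exponentially away from~$B_{2\rho}$. Hence
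\begin{equation*}
\|e^\vartheta Pe^{-\vartheta}U\|_{\ell^2(\T)}\leq\|e^\varphi He^{-\varphi}U\|_{\ell^2(\Zd)}+Ce^{-cn}.
\end{equation*}
It remains to bound the left side from below, and we may assume that it is at most~$\eta$.

\smallskip
\emph{Step 2. Replacing~$P$ by~$\sA$.} Let $P_k:=i(\partial_kp)(D)$. On~$\Zd$, its kernel is that of~$p(D)$ multiplied by~$(x-y)_k$. Put $B:=\sum_k(\partial_k\vartheta)P_k$, so that~$\|B\|\leq C\eta$. Taylor expansion of~$e^{\vartheta(x)-\vartheta(y)}$ and Schur's test give
\begin{equation*}
e^\vartheta Pe^{-\vartheta}=P+B+O(\lambda\eta+\eta^2+N^{-1})=P+B+O(L^{-6}\eta).
\end{equation*}
In particular $\|PU\|\leq C\eta$, and so $\|p(D)U\|\leq CL^{-6}$. Let~$V$ be given by~\eqref{e.approx}, and put~$S:=\sA(D)+B$. Then
\begin{equation}\label{e.replace}
\|U-V\|\leq CL^{-6}\qquad\text{and}\qquad\|SV-e^\vartheta Pe^{-\vartheta}U\|\leq CL^{-6}\eta\leq CN^{-1/2}L^{-2}.
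\end{equation}

\smallskip
\emph{Step 3. The commutator.} Each~$\partial_k\vartheta$ is a combination of at most~$C$ characters~$e^{i\theta\cdot x}$ of~$\T$, with~$|\theta|\leq C/n$ and with coefficients~$O(n/N)$. Hence every symbol~$m$ satisfies
\begin{equation*}
\|[m(D),\partial_k\vartheta]\|\leq CN^{-1}\operatorname{Lip}(m).
\end{equation*}
This shows that $\|[B^*,B]\|\leq C\eta/N$. Combined with~\eqref{e.Lip} and a Taylor expansion in the kernel of~$[p(D)^*,\partial_k\vartheta]$, it also gives
\begin{equation*}
[\sA(D)^*,\partial_k\vartheta]=\sum_l(\partial_k\partial_l\vartheta)P_l^*+O(L^{-6}N^{-1}).
\end{equation*}
Since Fourier multipliers commute with each other, we conclude that
\begin{equation*}
[S^*,S]=Y+Y^*+O(L^{-6}N^{-1}),\qquad Y:=\sum_{k,l}(\partial_k\partial_l\vartheta)P_l^*P_k=O(N^{-1}).
\end{equation*}
We have $\|SV\|^2\geq\langle V,[S^*,S]V\rangle$. On the right, we replace~$V$ by~$U$ using~\eqref{e.replace}, and then~$N\nabla^2\vartheta$ by~$Q$ using~\eqref{e.theta}. The result is
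\begin{equation*}
N\|SV\|^2\geq2\bigl\langle U,(\overline{\nabla p}\cdot Q\nabla p)(D)\,U\bigr\rangle-CL^{-4}.
\end{equation*}
By~\eqref{e.p} and~\eqref{e.pseudoconvex}, the real symbol $\overline{\nabla p}\cdot Q\nabla p$ is at least~$cL^{-3}$ on~$\Gamma_\zeta$. It is therefore at least $cL^{-3}-C|p|$ everywhere. As $\|p(D)U\|\leq CL^{-6}$, we obtain $N\|SV\|^2\geq cL^{-3}$. Together with~\eqref{e.replace}, this proves~\eqref{e.lattice}.
\end{proof}

\section{Doubling and analyticity at large scales}\label{s.proofs}

Both theorems follow from a Carleman inequality with power weights. Negative powers give Theorem~\ref{t.doubling}, and positive powers give Theorem~\ref{t.analytic} by duality. We write
\begin{equation*}
\|v\|_\sigma^2:=\int|x|_*^{2\sigma-d}|v|^2,\qquad\{v\}:=|v|+|x|_*|\nabla v|,\qquad\{f,F\}:=|x|_*^2|f|+|x|_*|F|.
\end{equation*}

\begin{proposition}\label{p.Carleman}
Let~$A:=22/\alpha$. There is a random variable~$\X$ satisfying~\eqref{e.tail} such that the following holds for every~$\sigma\in\Z+\frac12$ with~$N:=|\sigma|\geq3$. Set $r_N:=\X\vee CN(\log N)^A$. If~$v\in H^1$ has compact support in~$\Rd\setminus E_{r_N}$ and $\cL v=f+\nabla\cdot F$ in~$\Rd\setminus\{0\}$, then
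\begin{equation}\label{e.Carleman}
\|\{v\}\|_\sigma\leq\exp\Bigl(\frac{CN}{\log N}\Bigr)\|\{f,F\}\|_\sigma.
\end{equation}
\end{proposition}

\begin{proof}
Apply~\eqref{e.product} with a cutoff which equals one near~$\operatorname{supp}v$ and satisfies $|\nabla\chi|\leq C/|x|$. This allows us to assume that~$f$ and~$F$ have compact support outside~$E_{r_N/2}$. As in~\cite{AKS2}, we treat separately the scales above and below a power of~$N$. Set~$\gamma:=2+2/\alpha$.

\smallskip
\emph{Step 1. Scales above~$N^{\gamma-1}$.} Let~$\X_1$ be the least positive integer such that~$(z,\ell)$ is good whenever~$|z|\geq\X_1$ and~$\ell\geq|z|^{1/2}$. By~\eqref{e.good}, it satisfies~\eqref{e.tail}. We claim that, if~$v,f,F$ have compact support outside~$E_{r}$ with $r=C(\X_1\vee N^{\gamma-1})$, then
\begin{equation}\label{e.outer}
\|\{v\}\|_\sigma\leq CN^2\|\{f,F\}\|_\sigma.
\end{equation}
Testing the equation with~$|x|_*^{2\sigma+2-d}v$ gives
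\begin{equation}\label{e.Cacc}
\|\{v\}\|_\sigma\leq CN\|v\|_\sigma+C\|\{f,F\}\|_\sigma.
\end{equation}
To estimate~$\|v\|_\sigma$, we solve $-\nabla\cdot\ahom\nabla w=|x|_*^{2\sigma-d}v$ in~$\Rd\setminus\{0\}$. In coordinates in which~$\ahom=I_d$, write $w=|x|^\mu\widetilde w(t,x/|x|)$ with~$t=\log|x|$ and~$\mu:=\sigma+2-d$. On spherical harmonics of degree~$k$, the equation reads
\begin{equation*}
-(\partial_t+\mu-k)(\partial_t+\mu+k+d-2)\widetilde w=|x|^\sigma v.
\end{equation*}
Since~$\mu\in\Z+\frac12$, the Fourier transform in~$t$ produces a solution with $\|w\|_{-\mu}\leq4\|v\|_\sigma$. Interior estimates on balls of radius~$c|x|/N$ then give
\begin{equation*}
\bigl\||x|_*^k\nabla^kw\bigr\|_{-\mu}\leq CN^k\|v\|_\sigma,\qquad k=0,1,2.
\end{equation*}
The equations for~$w$ and~$v$ imply
\begin{equation*}
\|v\|_\sigma^2=\int(fw-F\cdot\nabla w)-\int\nabla w\cdot(\a-\ahom)\nabla v.
\end{equation*}
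Split the last integral by a partition of unity subordinate to cubes $z+\ell[-1,1]^d$, with $\ell\simeq c|z|/N$, whose doubles have bounded overlap. These pairs~$(z,\ell)$ are good, and the weights are constant on each double up to a factor~$C$. By Lemma~\ref{l.flux}, one cube contributes at most
\begin{equation*}
C\bigl(\ell^{-\alpha}\|\nabla v\|+\ell\|f\|+\|F\|\bigr)\bigl(\|\nabla w\|+\ell\|\nabla^2w\|\bigr),
\end{equation*}
with norms over~$z+\ell\cQ$. Summing by the Cauchy--Schwarz inequality, we find
\begin{equation*}
\|v\|_\sigma\leq CN\|\{f,F\}\|_\sigma+CN(r/N)^{-\alpha}\|\{v\}\|_\sigma.
\end{equation*}
We insert this into~\eqref{e.Cacc}. As $(r/N)^\alpha$ is at least a large multiple of~$N^2$, the last term is absorbed, and~\eqref{e.outer} follows.

\smallskip
\emph{Step 2. Scales between~$NL^A$ and~$N^\gamma$.} Let~$N$ be large. Put $t:=\log(|x|_*/N^\gamma)$ and
\begin{equation*}
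\varphi_2:=(\sigma-d/2)\,t,\qquad\varphi_1:=\varphi_2+NL^{-3}(t^2-3t).
\end{equation*}
For each~$z\in\Zd$ with $\frac12NL^A\leq|z|_*\leq e^3N^\gamma$ we have $|\nabla\varphi_1(z)|\simeq N/|z|$. Choose
\begin{equation*}
\ell:=\lceil\kappa/|\nabla\varphi_1(z)|\rceil\simeq|z|/N,\qquad\zeta:=\ell\nabla\varphi_1(z),\qquad Q:=N\ell^2\nabla^2\varphi_1(z).
\end{equation*}
Then~$\ell\geq L^{21/\alpha}$, $\kappa\leq|\zeta|\leq2\kappa$ and~$|Q|\leq C$. With primes denoting derivatives in~$t$, and~$\nu:=\ahom^{-1}z/|z|_*$,
\begin{equation*}
|z|_*^2\nabla^2\varphi_1(z)=\varphi_1''\,\nu\otimes\nu+\varphi_1'\,(\ahom^{-1}-2\nu\otimes\nu).
\end{equation*}
Since~$\zeta$ is parallel to~$\nu$, the terms with~$\varphi_1'$ cancel on the left side of~\eqref{e.pseudoconvex}. That side equals $N\ell^2|z|_*^{-2}\varphi_1''\,\zeta\cdot\ahom\zeta\geq cL^{-3}$. Thus Proposition~\ref{p.local} applies, with~$C_1$ depending only on~$(d,\Lambda)$.

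Let~$\mathcal G_N$ be the event that its conclusion holds for all these~$z$ and both signs of~$\sigma$. Then $\P[\mathcal G_N^c]\leq C\exp(-cL^3)$. On~$B_{\ell\rho}(z)$, the function~$\varphi_1$ differs from its quadratic Taylor polynomial by at most $C\rho^3/N^2\leq1$. So on~$\mathcal G_N$, for~$v,f,F$ supported in this ball,
\begin{equation*}
\bigl\|e^{\varphi_1}(|v|+\ell|\nabla v|)\bigr\|\leq CN^{1/2}L^{3/2}\bigl\|e^{\varphi_1}(\ell^2|f|+\ell|F|)\bigr\|.
\end{equation*}
Now let~$v,f,F$ be supported in $\{NL^A\leq|x|_*\leq e^2N^\gamma\}$. Take a partition of unity~$(\chi_i)$ of bounded overlap, subordinate to these balls, with $|\nabla\chi_i|\leq C/(\ell\rho)$. Apply the last inequality to each~$\chi_iv$ using~\eqref{e.product}, and sum the squares. The terms with~$v$ on the right carry the factor $CN^{1/2}L^{3/2}/\rho=CL^{-1/2}$ and are absorbed. In particular,
\begin{equation}\label{e.inner}
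\|e^{\varphi_1}\{v\}\|\leq CN^2\|e^{\varphi_1}\{f,F\}\|.
\end{equation}

\smallskip
\emph{Step 3. Gluing.} Fix a large~$N_0$. Let~$\mathcal N\geq N_0$ be the least integer such that~$\mathcal G_N$ holds for all~$N\in\N+\frac12$ with~$N\geq\mathcal N$. Then $\X:=C(\X_1\vee\mathcal N^\gamma)$ satisfies~\eqref{e.tail}. If~$N<\mathcal N$, then~\eqref{e.Carleman} follows from Step~1.

Suppose that~$N\geq\mathcal N$. Define~$\varphi:=\varphi_1$ for~$t\leq0$ and~$\varphi:=\varphi_2$ for~$t\geq0$. Let~$\chi_1(t)$ be a cutoff equal to one for~$t\leq1$ and to zero for~$t\geq2$, and put~$\chi_2(t):=\chi_1(-t)$. For~$i=1,2$ we have $\varphi_i\leq\varphi$ on~$\operatorname{supp}\chi_i$, and $\varphi_i\leq\varphi-2NL^{-3}$ on~$\operatorname{supp}\nabla\chi_i$. Applying~\eqref{e.inner} to~$\chi_1v$ and~\eqref{e.outer} to~$\chi_2v$ gives
\begin{equation*}
\|e^\varphi\{v\}\|\leq CN^2\|e^\varphi\{f,F\}\|+CN^2e^{-2NL^{-3}}\|e^\varphi\{v\}\|.
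\end{equation*}
The last term is absorbed. Since $0\leq\varphi-\varphi_2\leq CN/L$ for~$|x|_*\geq1$, we obtain~\eqref{e.Carleman}.
\end{proof}

In the remaining proofs we enlarge~$\X$ by a constant factor when needed.

\begin{proof}[Proof of Theorem~\ref{t.doubling}]
For~$N\in\N+\frac12$ with~$N\geq10$, set $I(s):=s^{-N}\|u\|_{\uL^2(E_s)}$. We first show that, with $\Lambda_N:=\exp(CN/\log N)$,
\begin{equation}\label{e.Hadamard}
I(s)\leq\Lambda_N\bigl(I(r)+I(R)\bigr)\qquad\text{whenever }2r_N\leq r\leq s\leq R.
\end{equation}
This is trivial if $s\geq(1-2/N)R$. Otherwise, let~$\chi$ be a cutoff with $|\nabla\chi|\leq CN/|x|$ which equals one on $E_{(1-2/N)R}\setminus E_{(1-1/N)r}$ and vanishes outside $E_{(1-1/N)R}\setminus E_{(1-2/N)r}$. By~\eqref{e.product} and the Caccioppoli inequality, $\cL(\chi u)=f+\nabla\cdot F$ with
\begin{equation*}
\|\{f,F\}\|_{-N}\leq CN^2\bigl(I(r)+I(R)\bigr).
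\end{equation*}
We also have $I(s)\leq C\|\chi u\|_{-N}+I(r)$. So~\eqref{e.Hadamard} follows from Proposition~\ref{p.Carleman} with~$\sigma=-N$.

Now take the least~$N$ as above for which $2^N\geq2\Lambda_NM$. Then
\begin{equation*}
N\leq C\log M,\qquad\Lambda_N\leq M^{C/\log\log M},\qquad2^N\leq C\Lambda_NM.
\end{equation*}
Let~$r\in[4r_N,R]$. The hypothesis on~$u$ and~\eqref{e.Hadamard} give
\begin{equation*}
I(R)\leq2^{-N}M\,I(R/2)\leq\tfrac12\bigl(I(r/2)+I(R)\bigr),
\end{equation*}
and thus~$I(R)\leq I(r/2)$. A second use of~\eqref{e.Hadamard} gives $I(r)\leq2\Lambda_NI(r/2)$, which implies~\eqref{e.doubling}.

For~\eqref{e.threeball}, we may assume that~$u\not\equiv0$ in~$E_{r/2}$. Let~$M'$ be the larger of~$16$ and $\|u\|_{\uL^2(E_r)}/\|u\|_{\uL^2(E_{r/2})}$. Then~$M'$ is at most~$C$ times this ratio, and~$M'\leq M^C$ by~\eqref{e.doubling}. After enlarging the minimal scale by a constant factor, we can apply~\eqref{e.doubling} with~$(M',r,r/2)$ in place of~$(M,R,r)$. This yields
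\begin{equation*}
\|u\|_{\uL^2(E_{r/2})}\leq M'M^{C/\log\log M}\|u\|_{\uL^2(E_{r/4})},
\end{equation*}
and~\eqref{e.threeball} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.analytic}]
Put~$\mu:=m+\frac12$ and~$N=\sigma:=\mu+d-2$. We may assume that $\|u\|_{\uL^2(E_R)}=1$ and~$R\geq4r_N$, since for smaller~$R$ we can take~$\psi=0$. Let~$\mathcal Y$ be the Hilbert space of $w\in H^1_{\mathrm{loc}}(\Rd\setminus\{0\})$ with
\begin{equation*}
\|w\|_{\mathcal Y}^2:=\|w\|_{-\mu}^2+\bigl\||x|_*\nabla w\bigr\|_{-\mu}^2<\infty.
\end{equation*}
Let~$v\in H^1$ have compact support outside~$E_{r_N}$. By the Riesz representation theorem, $\cL v=f+\nabla\cdot F$ with $\|\{f,F\}\|_\sigma\leq C\|\cL v\|_{\mathcal Y^*}$. Proposition~\ref{p.Carleman} therefore gives $\|\{v\}\|_\sigma\leq C^m\|\cL v\|_{\mathcal Y^*}$.

Let~$\chi$ be a cutoff equal to one on~$E_{R/2}$ and supported in~$E_{3R/4}$. By~\eqref{e.product} and the Caccioppoli inequality,
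\begin{equation*}
\Bigl|\int\nabla v\cdot\a\nabla(\chi u)\Bigr|\leq C^mR^{-\mu}\|\{v\}\|_\sigma\leq C^mR^{-\mu}\|\cL v\|_{\mathcal Y^*}.
\end{equation*}
The Hahn--Banach theorem provides~$w\in\mathcal Y$ with $\|w\|_{\mathcal Y}\leq C^mR^{-\mu}$ and $\cL w=\cL(\chi u)$ outside~$E_{r_N}$. In particular, $w\in H^1_{\mathrm{loc}}(\Rd)$ and
\begin{equation}\label{e.w}
\|w\|_{\uL^2(E_r)}+r\|\nabla w\|_{\uL^2(E_r)}\leq(Cr/R)^\mu,\qquad\forall r>0.
\end{equation}

The distribution~$\cL(w-\chi u)$ is supported in~$E_{r_N}$. It acts on a test function~$\phi$ as $\int\nabla(\chi_0\phi)\cdot\a\nabla w$, where~$\chi_0$ is a cutoff equal to one near~$E_{r_N}$ and supported in~$E_{2r_N}$. Since~$d\geq3$, Hardy's inequality bounds this by $C\|\nabla w\|_{L^2(E_{2r_N})}\|\nabla\phi\|$. By the Lax--Milgram lemma, there is $w_0\in\dot H^1(\Rd)$ with $\cL w_0=\cL(w-\chi u)$ and $\|\nabla w_0\|\leq C\|\nabla w\|_{L^2(E_{2r_N})}$. Hardy's inequality and~\eqref{e.w} give, for~$r\geq r_N$,
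\begin{equation*}
\|w_0\|_{\uL^2(E_r)}\leq Cr^{1-d/2}\|\nabla w_0\|\leq(Cr_N/R)^\mu.
\end{equation*}
The function $\psi:=\chi u-w+w_0$ solves~\eqref{e.pde} in~$\Rd$ and grows at most like~$r^\mu$, so~$\psi\in\mathbb A_m$. Finally, $u-\psi=(1-\chi)u+w-w_0$, and the first term vanishes in~$E_{R/2}$. The estimate follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.cone}]
By stationarity, \eqref{e.Hadamard} holds for ellipsoids centered at any~$z\in\Zd$, with a random scale~$\X(z)$. By~\eqref{e.tail} and the Borel--Cantelli lemma, almost surely $\X(z)\leq|z|^{1/2}$ for large~$|z|$. Let~$z\to\infty$ in such a way that~$z+E_{\delta|z|}$ stays in the cone, for a fixed~$\delta>0$. We use~\eqref{e.Hadamard} with~$r=\delta|z|$, $s=2|z|$, $R=4|z|$ and $N\simeq|z|(\log|z|)^{-A-1/2}$. With constants now depending on~$u$ and~$\delta$, we get
\begin{equation*}
\|u\|_{L^2(B_{|z|})}\leq e^{o(N)}\bigl(C^Ne^{-c|z|}+2^{-N}\bigr)\longrightarrow0.\qedhere
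\end{equation*}
\end{proof}

\begin{remark}
We do not know whether the factors~$(\log\log M)^A$ and~$(\log m)^A$ can be removed. Our proof requires homogenization in every cube of side~$r/N$ near~$|x|=r$. A random checkerboard has monochromatic cubes of side~$c(\log r)^{1/d}$ there, so the method cannot give~$A<1/d$. Reaching the exact periodic scale would require an argument which tolerates such rare regions. We have also used the product structure~\eqref{e.field} in Proposition~\ref{p.A}, and the proof does not cover every field with finite range of dependence.
\end{remark}

\end{document}
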